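\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em}
\title{Isolated singularities of fully nonlinear Yamabe equations
for general background metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
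\begin{document}
\maketitle

\begin{abstract}
We consider the $\sigma_k$-Yamabe equation, and general concave
equations for the Schouten tensor, near an isolated singularity. The
background metric is smooth and need not be conformally flat. All these
equations are shown to obey the critical upper bound when
$3\le n\le29$, and this range is optimal for the class. For $\sigma_k$
the bound also holds when $n\le2k+15$, and when $n=2k+16$ and the
conformal metric is complete. It holds in all dimensions if the Weyl
tensor or its gradient is nonzero at the singular point. In each of
these cases, a solution of the $\sigma_k$ equation with $2\le k<n/2$
either extends continuously or approaches a unique Fowler solution at a
power rate.

\medskip
\noindent\emph{Keywords.} $\sigma_k$-Yamabe equation, isolated
singularities, Fowler solutions.

\medskip
\noindent\emph{MSC (2020).} Primary 35J60. Secondary 35B40, 53C18, 53C21.
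\end{abstract}

\section{Introduction}
Consider a smooth metric $g$ on $\overline{B_1}\subset\R^n$, $n\ge3$,
written in geodesic normal coordinates at the origin. For $u>0$ put
$g_u=u^{4/(n-2)}g$. This paper concerns smooth positive solutions of
\begin{equation}\label{eq:main}
 f(\lambda(A_{g_u}))=1,\qquad\lambda(A_{g_u})\in\Gamma
 \qquad\text{in }B_1\setminus\{0\},
\end{equation}
where
\[
 A_g=\frac1{n-2}\Bigl(\mathrm{Ric}_g-\frac{R_g}{2(n-1)}g\Bigr)
\]
is the Schouten tensor and $\lambda(A_g)$ lists its eigenvalues
relative to $g$. Let $\sigma_k$ be the $k$th elementary symmetric
function and $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. We assume that
$\Gamma$ is an open convex symmetric cone with
$\Gamma_n\subset\Gamma\subset\Gamma_1$. The function
$f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is symmetric, concave
and homogeneous of degree one, with
\[
 \partial_if>0\ \text{in }\Gamma,\qquad f=0\ \text{on }\partial\Gamma,
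 \qquad f(\tfrac12,\dots,\tfrac12)=1.
\]
The main example is the $\sigma_k$-Yamabe equation \cite{V}, in which
$\Gamma=\Gamma_k$ and $f=2(\sigma_k/\binom nk)^{1/k}$. For $k=1$ it is
the Yamabe equation. For $k\ge3$ it is in general not variational
unless $g$ is locally conformally flat.

When $k=1$ and $g$ is flat, a nonremovable singularity is asymptotic to
a radial Fowler solution, by Caffarelli--Gidas--Spruck \cite{CGS} and
Korevaar et~al.~\cite{KMPS}. General metrics were treated by Marques
\cite{Marques} for $n\le5$ and by Xiong--Zhang \cite{XZ} for $n=6$.
Han et~al.~\cite{HJWXZ1,HJWXZ2} have now shown that the result holds
for all metrics exactly when $n\le29$. They replace moving spheres by
an adjoint integral identity. Liao \cite{Liao} developed this method
for the boundary Yamabe equation.

The fully nonlinear theory is well understood for flat $g$.
Chang--Han--Yang \cite{CHY} classified the radial solutions of the
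$\sigma_k$ equation. Li \cite{Li06} proved the critical upper bound and
asymptotic radial symmetry for \eqref{eq:main}, and Han--Li--Teixeira
\cite{HLT} proved convergence at a power rate to a radial solution of
the $\sigma_k$ equation. On curved backgrounds, singularities have been
analyzed for $k>n/2$, where the Ricci curvature of $g_u$ is positive
\cite{GV,TW}. For $2\le k<n/2$ and a background that is not conformally
flat, we know of no earlier proof of the critical upper bound or of the
Fowler asymptotics, in any dimension.

We prove both. Following Li--Nguyen \cite{LN}, define
$\mu_\Gamma\in[0,n-1]$ by $(-\mu_\Gamma,1,\dots,1)\in\partial\Gamma$,
and set
\[
 m_\Gamma=n\,\frac{\mu_\Gamma-1}{\mu_\Gamma+1}.
\]
For $\Gamma_k$ one has $\mu_\Gamma=(n-k)/k$ and $m_\Gamma=n-2k$. We
write $W_g$ for the Weyl tensor.

\begin{theorem}\label{thm:upper}
Let $u$ solve \eqref{eq:main}, and suppose that at least one of these
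conditions is satisfied.
\begin{enumerate}
\item $3\le n\le29$.
\item $m_\Gamma<16$. For $\Gamma_k$ this means $n\le2k+15$.
\item $m_\Gamma=16$, and all curves tending to the origin have infinite
$g_u$-length.
\item $|W_g(0)|+|\nabla W_g(0)|>0$.
\end{enumerate}
Then, near the origin,
\begin{equation}\label{eq:upper}
 u(x)\le C|x|^{-\frac{n-2}2}.
\end{equation}
\end{theorem}

\begin{remark}
The range in (i) cannot be enlarged for the class \eqref{eq:main},
since \eqref{eq:upper} can fail for $k=1$ whenever $n\ge30$
\cite{HJWXZ2}. We do not claim optimality for a fixed $k\ge2$.
\end{remark}

Now let $2\le k<n/2$. The radial function
$u=r^{-(n-2)/2}e^{-(n-2)\xi(-\log r)/2}$ solves the flat $\sigma_k$
equation exactly when $|\xi'|<1$ and
\begin{equation}\label{eq:ode}
 (1-\xi'^2)^{k-1}\bigl(2k\xi''+(n-2k)(1-\xi'^2)\bigr)=ne^{-2k\xi}.
\end{equation}
This equation conserves
\[
 \cH(\xi,\xi')=e^{(2k-n)\xi}(1-\xi'^2)^k-e^{-n\xi}.
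\]
If $\cH\le0$, then $\xi''>0$ and $\xi$ is unbounded. The function $\cH$
has a nondegenerate maximum $\cH_c>0$ at the constant solution, and
each level in $(0,\cH_c)$ is a single periodic orbit \cite{CHY}. We
call the solutions $u_F$ with $\cH>0$ Fowler solutions.

\begin{theorem}\label{thm:fowler}
Let $2\le k<n/2$, and let $u$ solve the $\sigma_k$-Yamabe equation
under one of the conditions of Theorem~\ref{thm:upper}. Then either $u$
extends to a positive continuous function on $B_1$, or there are a
unique Fowler solution $u_F$ and $\alpha>0$ such that
\begin{equation}\label{eq:fowler}
 u(x)=u_F(|x|)\bigl(1+O(|x|^\alpha)\bigr)\qquad\text{as }x\to0.
\end{equation}
In particular, this alternative holds for every smooth metric if
$n\le\max\{29,2k+15\}$.
\end{theorem}

Regularity beyond continuity in the first case is not studied here.

Our starting point is the adjoint argument of \cite{HJWXZ1} and
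\cite[Section 2]{Liao}. That argument needs little from the nonlinear
remainder: it must be nonnegative, and quadratically small where the
solution converges smoothly to a bubble. By concavity, \eqref{eq:main}
is the Yamabe equation with an extra term of exactly this kind. The
loss of ellipticity far from the bubble is therefore harmless. The
extra term adds a new quadratic form, whose sign we determine through
the Gauss--Bonnet curvature. For the lower bound we replace the part of
the solution beyond a neck by a smooth cap and use the adjoint argument
again. No variational structure is needed.

Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, and
Theorem~\ref{thm:fowler} in Sections~\ref{sec:lower} and
\ref{sec:fowler}. Appendix~\ref{app:quoted} states the results
(A1)--(A7) that we quote. Appendix~\ref{app:form} treats the quadratic
form.

\section{The critical upper bound}\label{sec:upper}
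Put $p=\frac{n+2}{n-2}$, $c_1=\frac{n-2}{4(n-1)}$,
$c_2=\frac{n(n-2)}4$ and $L_g=\Delta_g-c_1R_g$. For a self-adjoint
endomorphism $A$ we write $f(A)$ and $A\in\Gamma$ in the obvious sense.
A bar denotes the mean over spheres centered at the origin.

If $\mu_\Gamma>1$, let $\mu=\mu_\Gamma$. Otherwise choose $\mu\in(1,2)$
so close to one that the number $m$ below is less than one. Set
\[
 \gamma=\mu-1,\qquad m=\frac{n\gamma}{\gamma+2}\in(0,n-2].
\]

\subsection{Reduction to a quadratic form}
By symmetry and homogeneity, the tangent plane of $f$ at $\frac12I$ is
$\frac2n\tr$. Thus $\Phi(A)=\frac2n\tr A-f(A)$ is nonnegative. Its
Hessian at $\frac12I$ is $O(n)$-invariant and vanishes on $I$, so
\begin{equation}\label{eq:Phi}
 \Phi(\tfrac12I+B)=\kappa|B^\circ|^2+O(|B|^3),\qquad\kappa\ge0,
\end{equation}
where $B^\circ$ is the trace-free part. Whenever $A_{g_u}\in\Gamma$,
the transformation law of scalar curvature reads
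\begin{equation}\label{eq:yamabe}
 -L_gu=c_2u^p\bigl(f(A_{g_u})+\Phi(A_{g_u})\bigr).
\end{equation}
In particular $-L_gu>0$. By (A7), for small $r$,
\begin{equation}\label{eq:min}
 \inf_{0<|x|\le r}u\ge c\min_{|x|=r}u.
\end{equation}

With $r=|y|$, let
\[
 U=\Bigl(\frac2{1+r^2}\Bigr)^{\frac{n-2}2},\qquad
 z=\frac{r^2-1}{r^2+1},\qquad Z=zU,\qquad
 \cL_0=-\Delta-pc_2U^{p-1}.
\]
Then $\cL_0Z=0$. The translates and dilates of $U$ are called bubbles.
Let $\cV_d$ be the space of symmetric matrices $H(y)$, with homogeneous
polynomial entries of degree $d$, such that $\tr H=0$ and $Hy=0$. Put
$\cV_{\le D}=\bigoplus_{d=2}^D\cV_d$. For trace-free $h$, the scalar
curvature of $e^h$ has linear and quadratic parts
\begin{equation}\label{eq:R12}
 R_1(h)=\partial_a\partial_bh_{ab},\qquad
 R_2(h)=-\tfrac14|\partial h|^2+\tfrac12|\diver h|^2-\diver(h\diver h).
\end{equation}

Let $D\ge2$, $n>4D$ and $H\in\cV_{\le D}$. Let $\psi_H$ be the solution
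of $\cL_0\psi_H=-c_1R_1(H)U$ given by (A5). Denote by $E_H$ the
derivative at $\tau=0$ of the Schouten endomorphism of
\begin{equation}\label{eq:path}
 g_\tau=(U+\tau\psi_H)^{\frac4{n-2}}e^{\tau H}.
\end{equation}
The equation for $\psi_H$ says that $\tr E_H=0$. Define the convergent
integrals
\begin{align*}
 \cQ_1(H)&=\int_{\R^n}Z\Bigl(\tfrac{p(p-1)}2c_2U^{p-2}\psi_H^2
              -c_1R_1(H)\psi_H-c_1R_2(H)U\Bigr),\\
 \cQ_2(H)&=\int_{\R^n}ZU^p|E_H|^2,
\end{align*}
and put $\cQ=\cQ_1+c_2\kappa\cQ_2$. Given $0<s<\min\{n/2,n-2\}$, let
$D$ be the largest integer less than $s/2$. We call $s$
\emph{admissible} if $D\le1$ or $\cQ$ is positive definite on
$\cV_{\le D}$.

Take positive functions $u_i$, points $x_i\to0$ and scales
$\eps_i\to0$. Let $\varphi_i$ and $\Theta_i$ be the conformal factor
and chart of (A4) centered at $x_i$, and put
\[
 g_i(y)=\bigl(\Theta_i^*g_{\varphi_i}\bigr)(\eps_iy),\qquad
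 v_i(y)=\eps_i^{\frac{n-2}2}(u_i/\varphi_i)(\Theta_i(\eps_iy)).
\]
Let $A_i$ be the Schouten endomorphism of $v_i^{4/(n-2)}g_i$. We speak
of a \emph{bubbling sequence with errors} $\nu_i\to0$ if
\begin{enumerate}[label=(\alph*)]
\item $u_i$ is smooth in $B_1$, or it is smooth in $B_1\setminus\{0\}$
and $|x_i|/\eps_i\to\infty$;
\item $v_i(0)=U(0)$, $\nabla v_i(0)=0$, and $v_i\to U$ in
$C^4_{\rm loc}(\R^n)$;
\item $A_i\in\Gamma$ and $f(A_i)=1+e_i$, where $e_i$ is supported in a
fixed ball and $\|e_i\|_{C^1}\le\nu_i$.
\end{enumerate}
Nonzero errors will occur only in Section~\ref{sec:lower}.

In the rest of this subsection we drop the index and write $g=e^h$ for
$g_i$. It is defined on $B_{\delta/\eps}$, where $\delta>0$ is small
and fixed. Estimates are asserted for large $i$, with constants
independent of $i$. Let $\eps^dH_d$, with $H_d\in\cV_d$, be the Taylor
term of $h$ of degree $d$, and put
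$|H|_\eps^2=\sum_{d=2}^D\eps^{2d}|H_d|^2$. Since $\tr h=0$ and $hy=0$,
the vector fields $(g^{-1}-I)\nabla w$ and $\diver h$ are tangent to
spheres. Hence, as in \cite[Section 2]{HJWXZ1},
\begin{equation}\label{eq:means}
 \overline{\Delta_gw}=\Delta\bar w,\qquad\overline{R_1(h)}=0,
\end{equation}
and $\Delta_g=\Delta$ on radial functions. By \eqref{eq:yamabe}, the
difference $w=v-U$ satisfies
\begin{equation}\label{eq:w}
 \begin{gathered}
 -\Delta_gw-pc_2U^{p-1}w=N-c_1R_gv,\\
 N=c_2(v^p-U^p-pU^{p-1}w)+c_2v^p(\Phi(A)+e).
 \end{gathered}
\end{equation}
Outside the support of $e$ we have $N\ge0$.

\begin{lemma}\label{lem:first}
Let $0<\beta<n-2$ and $M\to0$. Suppose that $\eps^\beta+\nu\le CM$, and
that $|\partial^jh|\le CM(1+r)^{\beta-j}$ on $B_{\delta/\eps}$ for
$j\le3$. Then $\|w\|_{C^2(B_R)}\le C_RM$ for each fixed $R$, and
\begin{equation}\label{eq:barrier}
 w\ge-CM(1+r)^\beta U\qquad\text{on }B_{\delta/\eps}.
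\end{equation}
If also $\nu=o(M)$ and $h/M\to H\in\cV_{\le D}$ in $C^2_{\rm loc}$,
then $w/M\to\psi_H$ in $C^2_{\rm loc}$.
\end{lemma}

\begin{proof}
We first note a Liouville property. Suppose that $\cL_0\omega=0$ in
$\R^n$, that $\omega(0)=0$ and $\nabla\omega(0)=0$, and that
$\liminf_{r\to\infty}\omega\ge0$. Uniqueness for the radial equation
gives $\bar\omega=0$, so $\overline{|\omega|}=2\overline{\omega_-}\to0$.
Interior estimates on annuli give $\omega\to0$ at infinity. Thus
$\omega=0$ by (A5).

Let $\cL=-L_g-pc_2U^{p-1}$ and $\phi=r^{\beta+2-n}$. We have
$-\Delta\phi=\beta(n-2-\beta)r^{-2}\phi$ and $|R_g|\le C\eps^2$. For a
large fixed $r_*$ and small $\delta$ it follows that
\[
 \cL\phi\ge cr^{-2}\phi,\qquad\cL w\ge-c_1R_gU\ge-CMr^{-2}\phi
 \qquad\text{for }r_*\le r\le\delta/\eps.
\]
On the outer sphere, $w\ge-U\ge-C\eps^\beta\phi$. Put
$K=M+\sup_{B_{r_*}}|w|$. The minimum principle for $w/\phi$, with (A7)
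at the puncture, proves \eqref{eq:barrier} with $K$ in place of $M$.

On a fixed ball, $U$ and $v$ both solve the fully nonlinear equation up
to an error $O(M)$ in $C^1$. By (b), their difference solves a linear
uniformly elliptic equation whose coefficients are bounded in $C^1$.
Since $w(0)=0$ and $w\ge-CK$, the Harnack and Schauder estimates bound
$w/K$ in $C^{2,1/2}_{\rm loc}$. Then \eqref{eq:Phi} gives
$N=O(K^2+\nu)$ locally.

If $K/M\to\infty$ along a subsequence, a limit of $w/K$ is a nonzero
function $\omega$ as in the first paragraph. Hence $K\le CM$. Under the
last hypothesis of the lemma, every limit $w_\infty$ of $w/M$ solves
$\cL_0w_\infty=-c_1R_1(H)U$. The Liouville property then applies to
$w_\infty-\psi_H$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $s$ be admissible. Every bubbling sequence satisfies
\begin{equation}\label{eq:jets}
 |H|_\eps^2\le C(\eps^s+\nu)
\end{equation}
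and
\begin{equation}\label{eq:inf}
 \inf_{|y|=R}v\le CR^{2-n},\qquad
 R=\min\bigl\{(\eps^s+\nu)^{-1/m},\ \eps^{-3/5}\bigr\}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The adjoint identity.}
Put $M^2=|H|_\eps^2+\eps^s+\nu$. Since $D<s/2\le D+1$, Taylor's formula
shows that Lemma~\ref{lem:first} applies with $\beta=s/2$. Together
with \eqref{eq:means}, the bounds on $h$ give
\[
 |R_g|\le C\min\{\eps^2,\ M(1+r)^{s/2-2}\},\qquad
 |\overline{R_g}|\le CM^2(1+r)^{s-2}.
\]
Using $\overline{|w|}=\bar w+2\overline{w_-}$ and \eqref{eq:barrier},
we obtain
\begin{equation}\label{eq:Rv}
 |\overline{R_gv}|\le CM^2(1+r)^{s-n}+C\eps^2(\bar w)_+ .
\end{equation}
Test \eqref{eq:w} against $Z$. By \eqref{eq:means}, the flux
$J=r^{n-1}(\bar w'Z-\bar wZ')$ satisfies
\begin{equation}\label{eq:adjoint}
 J'=r^{n-1}Z\bigl(c_1\overline{R_gv}-\bar N\bigr).
\end{equation}
On each fixed ball the bracket is $O(M^2)$. As $\bar w(0)=0$, both
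$\bar w$ and $J$ are $O(M^2)$ there.

For $r\ge r_*$ we have $Z>0$ and $N\ge0$, so
$J'\le c_1r^{n-1}Z\,\overline{R_gv}$. By (A7) this inequality holds in
distributions across the radius of the puncture, and $\bar w$ is
locally Lipschitz. Let $r_2=\eps^{-s/(n-2)}$, so that $\eps r_2\to0$.
For fixed $\rho\ge r_*$ and $\rho\le r\le r_2$, \eqref{eq:Rv} yields
\begin{equation}\label{eq:J}
 J(r)\le J(\rho)+CM^2\rho^{s+2-n}+o(1)\sup_{[r_*,r_2]}(\bar w)_+,
\end{equation}
where $C$ does not depend on $\rho$. Moreover,
\begin{equation}\label{eq:variation}
 \bar w(r)=\frac{Z(r)}{Z(\rho)}\bar w(\rho)
 +Z(r)\int_\rho^r\frac{J(t)\dd t}{t^{n-1}Z(t)^2}.
\end{equation}
The weight $Z(r)\int_\rho^rt^{1-n}Z^{-2}\dd t$ is bounded, and it has a
positive limit as $r\to\infty$. Taking $\rho=r_*$ and absorbing the
last term of \eqref{eq:J}, we find
\begin{equation}\label{eq:wbar}
 \bar w\le CM^2\qquad\text{on }[r_*,r_2].
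\end{equation}

\emph{Step 2. Proof of \eqref{eq:jets}.}
If \eqref{eq:jets} fails, then $\eps^s+\nu=o(M^2)$ along a subsequence,
and $h/M$ converges locally to some $H\in\cV_{\le D}$ with $H\ne0$. By
Lemma~\ref{lem:first}, $w/M\to\psi_H$. Hence $(A-\frac12I)/M\to E_H$.
From \eqref{eq:Phi}, \eqref{eq:means} and \eqref{eq:adjoint} we get
\[
 \lim_{\rho\to\infty}\lim_{i\to\infty}\frac{J(\rho)}{M^2}
 =-\frac{\cQ(H)}{|\mathbb S^{n-1}|}<0.
\]
For a large fixed $\rho$, \eqref{eq:J} and \eqref{eq:wbar} give
$J\le-cM^2$ on $[\rho,r_2]$. Then $\bar w(r_2)\le-c'M^2$ by
\eqref{eq:variation}. But $v>0$ implies
$\bar w(r_2)\ge-U(r_2)\ge-C\eps^s$, a contradiction.

\emph{Step 3. The logarithmic mean.}
Put $r_1=(\eps^s+\nu)^{-1/n}$ and
$\zeta=\frac2{n-2}\log(r^{n-2}v)$. Then $r_1\le\eps^{-1/2}$ and
$2r_1\le\min\{r_2,R\}$. On $[r_1,2r_1]$, \eqref{eq:wbar} and
\eqref{eq:jets} give $\bar w/U\le Cr_1^{-2}$. Apply
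Lemma~\ref{lem:first} once more, with $\beta=\min\{s,2\}$ and with
$\eps^\beta+\nu$ in place of $M$. On the same annulus it gives
$w/U\ge-C(\eps^\beta+\nu)r_1^\beta\ge-Cr_1^{-2}$. Using Jensen's
inequality for the upper estimate, we obtain
\begin{equation}\label{eq:start}
 |\bar\zeta-\log2|\le Cr_1^{-2}\qquad\text{for }r_1\le r\le2r_1.
\end{equation}

Let $t=\log r$ and $g_c=r^{-2}g$. For $g_c$, the $t$-lines are unit
speed geodesics orthogonal to the spheres, and every sphere has the
standard volume form. In particular the spheres are minimal. We have
$v^{4/(n-2)}g=e^{-2\xi}g_c$ with $\xi=t-\zeta$. The Schouten tensor of
this metric is
\begin{equation}\label{eq:B}
 B[\xi]=\nabla^2\xi+\dd\xi\otimes\dd\xi-\tfrac12|\nabla\xi|^2g_c+A_{g_c}.
\end{equation}
Here $A_{g_c}=\frac12g_c-\dd t^2+\nabla^2t+A_g$. By (A4),
$|A_g|_{g_c}\le C(\eps r)^3$, which is at most $Cr^{-2}$ for $r\le R$.

Average the matrix $B[\xi]$ over the orthogonal maps fixing
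$\partial_t$. The result has eigenvalues
$(\chi_1,\chi_2,\dots,\chi_2)\in\Gamma$. Then $\chi_1+\mu\chi_2\ge0$.
For $\chi_2>0$ this is the definition of $\mu_\Gamma$, and otherwise it
follows from $\Gamma\subset\Gamma_1$. With $T$ denoting tangential
derivatives, we conclude that
\[
 \xi_{tt}+\frac\mu{n-1}\Delta_T\xi+\frac\gamma2(1-\xi_t^2)
 -\Bigl(\frac{1+\mu}2-\frac\mu{n-1}\Bigr)|\nabla_T\xi|^2\ge-Cr^{-2}.
\]
Discard the nonpositive term in $\nabla_T\xi$ and use
$\frac12(1-\xi_t^2)\le1-\xi_t=\zeta_t$. This gives the linear inequality
\[
 \zeta_{tt}+\frac\mu{n-1}\Delta_T\zeta-\gamma\zeta_t\le Cr^{-2}.
\]
It extends across the puncture by (A7). Taking means, we get
$(r^{-\gamma}\bar\zeta_t)_t\le Cr^{-2-\gamma}$. With \eqref{eq:start}
this implies $\bar\zeta_t\le Cr_1^{-2-\gamma}r^\gamma$ for
$2r_1\le r\le R$. Since $r_1^{(2+\gamma)/\gamma}=(\eps^s+\nu)^{-1/m}\ge R$,
integration gives $\bar\zeta\le C$ at $r=R$. This proves \eqref{eq:inf}.
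\end{proof}

\subsection{The dimension ranges and the endpoint}
From now on let
\begin{equation}\label{eq:s}
 s=\frac n2-\frac34\quad\text{if }n\le29,\qquad s=8\quad\text{if }n\ge30.
\end{equation}
Then $D\le6$ in the first case and $D=3$ in the second. By
Proposition~\ref{prop:form}, $s$ is admissible.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose that \eqref{eq:upper} fails along $x_i'\to0$. Maximize
$(|x_i'|/2-|x-x_i'|)^{(n-2)/2}u(x)$ over $|x-x_i'|\le|x_i'|/2$, and
rescale about a maximum point to unit height. The rescaled solutions
are uniformly bounded on balls whose radii tend to infinity. By (A1)
and (A2), a subsequence converges smoothly to a bubble. Recenter at the
nearby local maxima $x_i$ of $u$, and choose $\eps_i$ so that
$v_i(0)=U(0)$. We obtain a bubbling sequence with $u_i=u$ and $\nu_i=0$.

By \eqref{eq:inf}, there are points $\hat x_i\to0$ with
\[
 u(\hat x_i)\le C(\eps_i^{1/2}R_i)^{2-n},\qquad
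 R_i=\min\{\eps_i^{-s/m},\eps_i^{-3/5}\}.
\]
Under (i) or (ii) we have $2s>m$. Then $u(\hat x_i)\to0$, contrary to
\eqref{eq:min}. So assume $n\ge30$.

Under (iii), $2s=m$ and $u(\hat x_i)$ is bounded. By \eqref{eq:min},
$\min_{|x|=r}u$ is bounded as $r\to0$. The weak Harnack inequality then
bounds the averages of $u^{2/(n-2)}$ over dyadic annuli. Hence
$u^{2/(n-2)}|x|^{1-n}$ is integrable near the origin, and some ray has
finite $g_u$-length. This contradicts (iii).

Finally, $W_g(x_i)$ and $\nabla W_g(x_i)$ are linear functions of $H_2$
and $H_3$, respectively. Therefore (iv) implies, for any bubbling
sequence,
\begin{equation}\label{eq:weyl}
 |H|_\eps^2\ge c\,\eps^6.
\end{equation}
This contradicts \eqref{eq:jets} with $s=8$ and $\nu=0$.
\end{proof}

\section{The lower bound and continuous extension}\label{sec:lower}
In this section and the next, $u$ is as in Theorem~\ref{thm:fowler}.
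Thus $m=n-2k$, $\gamma=m/k$, and \eqref{eq:upper} holds.

\begin{proposition}\label{prop:lower}
Either $u$ extends to a positive continuous function, or
$u(x)\ge c|x|^{-(n-2)/2}$ near the origin.
\end{proposition}

If both alternatives fail, $g_u$ looks like an infinite chain of
spheres joined by thin necks. The Pohozaev identity will show that the
lengths of these necks grow exponentially. Proposition~\ref{prop:key}
will show that they do not.

\subsection{The Pohozaev invariant and the necks}
Let $S=\mathbb S^{n-1}$, $t=-\log|x|$ and $\xi=t-\frac2{n-2}\log u$.
Then $g_u=e^{-2\xi}g_c$, where $g_c=|x|^{-2}g$. This metric differs from
the product metric on $\R\times S$ by $O(e^{-2t})$, with all
derivatives. Define $B[\xi]$ by \eqref{eq:B}, and let $B_0[\xi]$ be the
same expression for the product metric. By \eqref{eq:upper} and (A1),
\begin{equation}\label{eq:cyl}
 f(B[\xi])=e^{-2\xi},\qquad\xi\ge-C,\qquad|\nabla\xi|+|\nabla^2\xi|\le C.
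\end{equation}
Consequently
\begin{equation}\label{eq:F}
 \mathcal F[\xi]:=\sigma_k(B_0[\xi])-2^{-k}\tbinom nke^{-2k\xi}=O(e^{-2t}).
\end{equation}
For a function of $t$ alone, $B_0[\xi]$ has the eigenvalues
$(\chi_1,\chi_2,\dots,\chi_2)$, where $\chi_2=\frac12(1-\xi'^2)$ and
$\chi_1=\xi''-\chi_2$.

Let $B_T$ be the restriction of $B_0[\xi]$ to $TS$. As in \cite{HLT},
define
\[
 P(t)=\frac1{|S|}\int_S\Bigl(2^k\tbinom{n-1}k^{-1}e^{-m\xi}\sigma_k(B_T)
       -e^{-n\xi}\Bigr).
\]
For radial functions $P=\cH$. The metric $e^{-2\xi}(\dd t^2+g_S)$ is
conformally flat, so the $k$th Newton tensor of its Schouten tensor is
divergence free \cite{V}. Pairing it with the conformal field
$\partial_t$ gives
\[
 \frac{\dd}{\dd t}\int_Se^{-m\xi}\sigma_k(B_T)
 =-(n-k)\int_S\xi_te^{-m\xi}\sigma_k(B_0[\xi]).
\]
By \eqref{eq:F}, $P'=O(e^{-2t})$. Hence, for some $P_\infty\in\R$,
\begin{equation}\label{eq:P}
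 |P(t)-P_\infty|\le Ce^{-2t},\qquad|P(t)|\le Ce^{-m\bar\xi(t)}.
\end{equation}

\begin{lemma}\label{lem:neck}
For each $\eta\in(0,\frac14)$ there are $\Lambda_\eta,T_\eta>0$ with the
following properties.
\begin{enumerate}
\item If $t\ge\Lambda_\eta$ and $\bar\xi(t)\ge\Lambda_\eta$, then
$|\nabla_S\xi|\le\eta$ and $|\xi_t|\le1+\eta$ on $\{t\}\times S$. If in
addition $\bar\xi'(t)=0$, then $P(t)\ge\frac12e^{-m\bar\xi(t)}$.
\item If $t_1\ge\Lambda_\eta$, $\bar\xi\ge\Lambda_\eta$ on $[t_1,b]$,
and $\bar\xi'(b)\ge0$, then
\[
 u(x)\le e^{C\eta}\max_{|x'|=e^{-t_1}}u(x')
 \qquad\text{for }t_1\le-\log|x|\le b-T_\eta,
\]
where $C$ is independent of $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Proof of (i).}
Suppose $t_j\to\infty$ and $\bar\xi(t_j)\to\infty$. A subsequence of
$\xi(t_j+\cdot)-\bar\xi(t_j)$ converges in $C^1_{\rm loc}$ to a
$C^{1,1}$ viscosity solution $\xi_\infty$ of
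$B_0[\xi_\infty]\in\partial\Gamma_k$. By (A3), $\xi_\infty$ depends
only on $t$. Almost everywhere, $\chi_2\ge0$ and
$\chi_2^{k-1}(\chi_1+\mu\chi_2)=0$. Also $\xi_\infty''=0$ almost
everywhere on $\{\chi_2=0\}$. Thus
\begin{equation}\label{eq:neckode}
 \xi_\infty''=-\frac\gamma2(1-\xi_\infty'^2),\qquad|\xi_\infty'|\le1.
\end{equation}
This proves the gradient bounds in (i).

If $\bar\xi'(t_j)=0$, then $\nabla\xi\to0$ on $\{t_j\}\times S$. There
$B_T=\frac12I+\Sigma+o(1)$, where $\Sigma=\nabla_S^2\omega+\omega I$
and $\omega=\xi-\bar\xi$. The tensor $\frac12I+\tau\Sigma$ is Codazzi
and bounded, so its Newton tensor $T_{k-1}$ is divergence free and
\[
 \frac{\dd}{\dd\tau}\int_S\sigma_k(\tfrac12I+\tau\Sigma)
 =\int_S\omega\tr T_{k-1}=o(1).
\]
Hence $e^{m\bar\xi(t_j)}P(t_j)\to1$.

\emph{Step 2. Proof of (ii).}
By \eqref{eq:neckode}, we can choose $T=T_\eta$ and then
$\Lambda=\Lambda_\eta$ as follows. If $b'\ge\Lambda$,
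$\bar\xi(b')\ge\Lambda$ and $\bar\xi'(b')\ge0$, then $\xi_t>1-\eta$ on
$[b'-2T,b'-T]\times S$. Taking $b'=b,\,b-T,\dots$ in turn gives
$\xi_t>1-\eta$ on $[t_1,t_2]\times S$, where $t_2=b-T$.

Let $\zeta(t)$ satisfy $\zeta'=1-q$, with
$q=\eta\bigl(e^{t_1-t}+e^{\gamma(t-t_2)/2}\bigr)$. The eigenvalues of
$B_0[\zeta]$ satisfy $\chi_2\ge\frac34q$ and
$-1-\frac23\gamma\le\chi_1/\chi_2\le1$. Since $1+\frac23\gamma<\mu$,
the matrices $B_0[\zeta]/q$ stay in a compact subset of $\Gamma_k$.
After enlarging $\Lambda$, both $e^{-2t}$ and $e^{-2\xi}$ are as small
as we like compared with $q$. Thus $B[\zeta]\in\Gamma_k$ and
$f(B[\zeta])>e^{-2\xi}$.

At an interior minimum of $\xi-\zeta$ we would have
$B[\xi]\ge B[\zeta]$, contrary to \eqref{eq:cyl}. At $t_2$ we have
$(\xi-\zeta)_t>0$. So the minimum is attained at $t_1$. As
$\int q\le C\eta$, (ii) follows.
\end{proof}

\subsection{Capping a neck and the lower bound}
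The next lemma removes everything beyond a neck. It introduces an error
whose size is determined by the radius of the neck.

\begin{lemma}\label{lem:cap}
Let $2k<n'<n$, and let $V$ be a bubble with $V(0)=1$. There is
$\eta_0>0$ with the following property. Suppose that $\rho_j\to0$ and
$d_j\to0$, that $v_j(y)=\rho_j^{(n-2)/2}u(\rho_jy)$ converges to $V$ in
$C^\infty_{\rm loc}(\R^n\setminus\{0\})$, and that
\[
 v_j\le e^{\eta_0}\qquad\text{for }d_j\le|y|\le d_*
\]
with a fixed $d_*>0$. Then there is a bubbling sequence $u_j$, equal to
$u$ for $|x|\ge\rho_j$, with
\[
 \eps_j\asymp\rho_j,\qquad|x_j|\le C\rho_j,\qquad\nu_j=Cd_j^{\,n'-2k}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. The cap.}
The linearization of the flat equation at $V$ is a positive multiple of
$-\Delta-pc_2V^{p-1}$. Its Dirichlet problem on $B_\delta$ is
invertible for small $\delta$. By the implicit function theorem, the
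equation for the metric $g(\rho_j\,\cdot)$ has a solution $\tilde v_j$
on $B_\delta$ with $\tilde v_j=v_j$ on $\partial B_\delta$ and
$\tilde v_j\to V$ in $C^6(\overline{B_\delta})$.

Drop the index. Let $\tilde g$ be the metric defined by $\tilde v$. Its
Schouten endomorphism satisfies $f(\tilde A)=1$ and
$\tilde A\to\frac12I$. The function
$\phi=\frac2{n-2}\log(\tilde v/v)$ vanishes on $\partial B_\delta$. In
the metric $\tilde g$ it solves
\begin{equation}\label{eq:phi}
 f\bigl(\tilde A+\nabla^2\phi+\dd\phi\otimes\dd\phi
      -\tfrac12|\nabla\phi|^2I\bigr)=e^{-2\phi}
 \qquad\text{in }B_\delta\setminus\{0\}.
\end{equation}
The matrix $F=Df(\tilde A)$ tends to $\frac2nI$, so it pairs
nonpositively with the sum of the gradient terms. By concavity,
$F^{ab}\nabla_{ab}\phi+2\phi\ge0$. For small $\delta$, the function
$r^{-1/2}$ is a strict supersolution of this operator. By
\eqref{eq:min}, $\phi$ is bounded above. Hence $r^{1/2}\phi$ has no
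positive maximum, and $\phi\le0$.

\emph{Step 2. A radial barrier.}
For $\nu>0$ put
\[
 X=\nu r^{-n'},\qquad Y=(1+X)^{1/k}-1,\qquad
 \psi(r)=\frac12\int_r^\infty tY(t)\dd t.
\]
We have $2<n'/k\le-rY'/Y\le n'$. Hence $\psi\asymp r^2Y$, and the
Euclidean matrix $\Xi=-D^2\psi$ satisfies $|\Xi|\le CY$. The
eigenvalues of $\frac12I+\Xi$ are $(\chi_1,\chi_2,\dots,\chi_2)$, with
\[
 \chi_2=\frac{1+Y}2,\qquad
 \frac{\chi_1}{\chi_2}=1-\frac{n'}k\frac X{1+X}\ge1-\frac{n'}k>-\mu.
\]
Direct substitution gives
\[
 f(\tfrac12I+\Xi)=\bigl(1+(1-n'/n)X\bigr)^{1/k}\ge1+(1-n'/n)Y.
\]
The segments from $\frac12I$ to $\frac12I+\Xi$ lie in a fixed closed
subcone of $\Gamma_k\cup\{0\}$ and stay away from zero. On a slightly
larger set of this kind, $Df$ and $D^2f$ are bounded. Therefore
\[
 f(\tilde A+\Xi)-f(\tilde A)=f(\tfrac12I+\Xi)-1+o(1)Y
\]
uniformly in $r$ and $\nu$. For some $c_0=c_0(n',n,k)\in(0,1)$ we get
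$\tilde A+\Xi-c_0YI\in\Gamma_k$ and
\begin{equation}\label{eq:strict}
 f(\tilde A+\Xi-c_0YI)\ge1+c_0Y.
\end{equation}

\emph{Step 3. Comparison and gluing.}
Since $V(0)=1$ and $v\to V$ away from zero, the hypothesis gives
$\phi\ge-2\eta_0$ on $d\le r\le\delta$ for large $j$. Choose $\nu$ so
that $\psi(d)=2\eta_0$. Then $Y(d)\asymp\eta_0d^{-2}$, and
$\nu\le Cd^{\,n'-2k}$.

Put $\psi_\tau=\psi+\tau(2\delta^2-r^2)$. Let $\tau\ge0$ be the least
number with $\phi+\psi_\tau\ge0$ on this annulus. Then
$\delta^2\tau\le2\eta_0$, and $r^2Y\le C\eta_0$ on the annulus. Suppose
$\tau>0$. Then $-\psi_\tau$ touches $\phi$ from below at an interior
point. At that point \eqref{eq:phi} gives
\[
 e^{2\psi_\tau}\ge f(\tilde A+\Xi+2\tau I+E),\qquad
 |E|\le C(\delta+\eta_0+o(1))(Y+\tau).
\]
The matrix $E$ collects the gradient terms and the difference between
the $\tilde g$-Hessian and the Euclidean one. Here we used
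$|\nabla\psi_\tau|\le Cr(Y+\tau)$ and $V(0)=1$, and $C$ is independent
of $\delta$ and $\eta_0$. For small $\delta$ and $\eta_0$ we have
$E\ge-c_0(Y+\tau)I$. So the matrix above lies in $\Gamma_k$, and
\eqref{eq:strict} and the superadditivity of $f$ yield
\[
 1+c_0Y+2\tau\le e^{2\psi_\tau}\le1+C\delta^2(Y+\tau).
\]
This is impossible for small $\delta$. Thus $\tau=0$, and
$-C\nu\le\phi\le0$ for $\delta/8\le r\le\delta$.

On this last annulus $\phi$ solves a homogeneous linear uniformly
elliptic equation. Hence $\|\phi\|_{C^3}\le C\nu$ on
$\delta/4\le r\le\delta/2$. Take a cutoff $\chi$ equal to zero on
$B_{\delta/4}$ and to one outside $B_{\delta/2}$. In $B_\delta$,
replace $v$ by $\tilde v\,e^{-(n-2)\chi\phi/2}$. The new functions are
smooth, converge to $V$ in $C^4_{\rm loc}(\R^n)$, and solve the
equation up to $O(\nu)$ in $C^1$. Recentering at their local maxima
near the center of $V$ completes the proof.
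\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
If $\bar\xi$ is bounded, the lower bound follows from \eqref{eq:cyl}.

Suppose $\bar\xi\to\infty$. Then $\bar\xi'(b)\ge0$ for arbitrarily
large $b$. By Lemma~\ref{lem:neck},
$\limsup_{x\to0}u\le e^{C\eta}\min_{|x|=r}u$ for all small $r$. Since
$\eta$ is arbitrary, $u$ has a finite limit. This limit is positive by
\eqref{eq:min}.

It remains to exclude the case
$\liminf\bar\xi<\limsup\bar\xi=\infty$. In this case $P_\infty=0$ by
\eqref{eq:P}.

\emph{Step 1. Exponential growth of the necks.}
Fix $\Lambda>\max\{\Lambda_{1/8},\liminf\bar\xi\}$, and
$t_0\ge\Lambda$ with $\bar\xi(t_0)<\Lambda$. List in order the
components $I_j$ of $\{t>t_0:\bar\xi>\Lambda\}$ on which the maximum
$\ell_j$ of $\bar\xi$ is at least $2\Lambda$. There are infinitely
many, they are bounded, and $|I_j|\ge c\ell_j$ by \eqref{eq:cyl}. Let
$t_j$ be the left endpoint of $I_j$, and let $b_j\in I_j$ be a maximum
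point. Lemma~\ref{lem:neck}(i) and \eqref{eq:P} show that
\begin{equation}\label{eq:critical}
 \bar\xi(t)\ge2t/m-C\qquad\text{at every critical point }t\in I_j.
\end{equation}
Hence $\ell_j\ge cb_j\ge c'\sum_{i<j}\ell_i$ for large $j$. These sums
therefore grow exponentially, and so does
$\ell_j^*=\max_{i\le j}\ell_i$. For some $\theta>0$, along a
subsequence,
\begin{equation}\label{eq:jump}
 \ell_j\ge(1+\theta)\ell_{j-1}^*.
\end{equation}

\emph{Step 2. Capping the $j$th neck.}
By (A1), a further subsequence of $\xi(t_j+\cdot)$ converges smoothly
to a flat solution with $P\equiv0$. By (A2), it comes from a bubble or
is radial. In the radial case $\cH=0$, so \eqref{eq:ode} makes it a
translate of $\log\cosh t$, which again comes from a bubble. Taking for
$\rho_j$ a suitable fixed multiple of $e^{-t_j}$, we get $v_j\to V$
with $V(0)=1$, in the notation of Lemma~\ref{lem:cap}.

Fix $n'$ close to $n$, and then $\eta$ small. Choose $T'$ so large
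that, for large $j$, we have $\bar\xi(t_j+T')>\Lambda_\eta$ and
$v_j\le e^\eta$ on the corresponding sphere. Since $\ell_j\to\infty$,
we have $b_j-t_j\to\infty$. By \eqref{eq:critical},
$\bar\xi\ge\Lambda_\eta$ on all of $[t_j+T',b_j]$.
Lemma~\ref{lem:neck}(ii) now verifies the hypothesis of
Lemma~\ref{lem:cap} with $d_j=e^{T_\eta-b_j}/\rho_j$. Part (i) gives
\begin{equation}\label{eq:height}
 \ell_j\le(1+\eta)\log(1/d_j)+C.
\end{equation}

\emph{Step 3. Comparison with the earlier necks.}
Apply Proposition~\ref{prop:key} to the capped sequence. Since
$R_j\to\infty$ and $\rho_jR_j\to0$, it yields points $\hat x_j\to0$ with
\begin{equation}\label{eq:point}
 |\hat x_j|\asymp\rho_jR_j,\qquad
 u(\hat x_j)\le C(\rho_j^{1/2}R_j)^{2-n}.
\end{equation}
On the spheres $|x|=e^{-t_j}$ the function $u$ tends to infinity. So
$u(\hat x_j)\to\infty$ by \eqref{eq:min}, and $R_j=o(\eps_j^{-1/2})$.
It follows that
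\[
 R_j^{-m}=\eps_j^s+\nu_j,\qquad\eps_j^{m/2}=o(\eps_j^s+\nu_j).
\]
Under conditions (i)--(iii) of Theorem~\ref{thm:upper} we have
$2s\ge m$, so $\nu_j\ge\eps_j^s$ for large $j$. Under (iv) with
$n\ge30$, the same inequality follows from \eqref{eq:jets} and
\eqref{eq:weyl}. Therefore $R_j^{-m}\le Cd_j^{\,n'-2k}$.

By \eqref{eq:point}, $\xi\ge\log R_j-C$ at $\hat x_j$. This point has
cylindrical time less than $t_j$. Using \eqref{eq:height}, we obtain
\[
 \ell_{j-1}^*\ge\log R_j-C\ge\frac{n'-2k}{(n-2k)(1+\eta)}\,\ell_j-C.
\]
For $n'$ close to $n$ and $\eta$ small, this contradicts \eqref{eq:jump}.
\end{proof}

\section{Convergence to a Fowler solution}\label{sec:fowler}
By Proposition~\ref{prop:lower}, we may assume that $\xi$ is bounded.
By (A1), all its derivatives are bounded, and \eqref{eq:F} may be
differentiated. Every limit of translates $\xi(t_j+\cdot)$, with
$t_j\to\infty$, is a bounded flat solution. By (A2) it is radial. It is
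therefore a Fowler profile with $\cH=P_\infty\in(0,\cH_c]$.

We first obtain a rate for the symmetry. The proof combines the
explicit Jacobi fields used in \cite{KMPS,HLT} with a contraction of
tail suprema as in \cite[Section 4]{Liao}.

\begin{lemma}\label{lem:symmetry}
For some $\alpha>0$, the function $\xi-\bar\xi$ and its first two
derivatives are $O(e^{-\alpha t})$.
\end{lemma}

\begin{proof}
At a Fowler profile $\xi_F$, the linearization of $\mathcal F$ has the
form
\[
 a_2(t)\partial_t^2+a_1(t)\partial_t+a_0(t)+a_S(t)\Delta_S,\qquad
 a_2,a_S>0.
\]
Translations of $\R^n$ and the reflection $t\mapsto-t$ give the
solutions $e^{\pm t}(1\mp\xi_F')$ on spherical harmonics of degree one.
Their sum $\Psi$ is at least $c\cosh t$. It is a supersolution on
spherical harmonics of every degree $\ell\ge1$. If $\omega_\ell$ is a
bounded solution in such a degree, then $\omega_\ell/\Psi$ tends to
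zero at both ends. The maximum principle gives $\omega_\ell=0$. So a
bounded solution of the linearized equation with zero spherical means
vanishes.

Let $\omega$ be the derivative of $\xi$ along a rotation field of $S$.
Then $\bar\omega=0$ and $D\mathcal F[\xi]\omega=O(e^{-2t})$. Put
$\Omega(t)=\sup_{[t,\infty)\times S}|\omega|$. We claim that, for some
$L>0$ and all large $t$,
\[
 \Omega(t+L)\le\tfrac12\Omega(t)+e^{-t}.
\]
Otherwise this fails for some $t_j\to\infty$ and $L_j\to\infty$. Then
$\Omega(t_j)>e^{-t_j}$, and $|\omega|>\frac12\Omega(t_j)$ at a point
with time $s_j\ge t_j+L_j$. By Schauder estimates, a subsequence of
$\omega(s_j+\cdot)/\Omega(t_j)$ converges locally. Its limit is a
nonzero bounded solution of the linearized equation with zero spherical
means, which is impossible.

The claim gives exponential decay of $\nabla_S\xi$. Interpolation with
the bounds on higher derivatives completes the proof.
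\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fowler}]
The pair $(\bar\xi,\bar\xi')$ approaches the compact level set
$\{\cH=P_\infty\}$ in $\{|\xi'|<1\}$. By Lemma~\ref{lem:symmetry},
\eqref{eq:F} and \eqref{eq:P}, the function $\bar\xi$ solves
\eqref{eq:ode} up to $O(e^{-\alpha t})$, and
\[
 \cH(\bar\xi,\bar\xi')=P_\infty+O(e^{-\alpha t}).
\]
If $P_\infty=\cH_c$, the maximum is nondegenerate, so $\bar\xi$ is
within $O(e^{-\alpha t/2})$ of the constant solution.

Otherwise let $T(\cH)$ be the period, a smooth function near
$P_\infty$. As coordinates near the orbit, use $\cH$ and an angle
$\vartheta\in\R/\mathbb Z$ that advances at speed $1/T(\cH)$ along
exact solutions. Along $(\bar\xi,\bar\xi')$ we have
$\vartheta'=1/T(P_\infty)+O(e^{-\alpha t})$. Hence
$\vartheta-t/T(P_\infty)$ converges exponentially.

In both cases $\xi-\xi_F$ decays exponentially for a Fowler profile
$\xi_F$. This is \eqref{eq:fowler}. Two continuous periodic functions
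whose difference tends to zero coincide, so $u_F$ is unique.
\end{proof}

\appendix

\section{Results quoted from the literature}\label{app:quoted}

\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
\item \emph{Local estimates} \cite{GW,Chen,Li09}. Let $u\le b$ solve
the equation in \eqref{eq:main} on all of $B_2$, for a metric in a
$C^\infty$-compact family. Then
$|\nabla\log u|+|\nabla^2\log u|\le C$ in $B_1$, with $C$ independent
of $u$. If also $u(0)\ge1/b$, the Evans--Krylov and Schauder theorems
bound all derivatives of $u$ in $B_1$.

\item \emph{Global flat solutions} \cite{LL,Li06}. A positive $C^2$
solution of the flat equation on $\R^n$ is a bubble. A positive $C^2$
solution on $\R^n\setminus\{0\}$ either extends to a solution on $\R^n$
or is radial.

\item \emph{The degenerate equation} \cite{Li09}. For flat $g$, a
positive locally Lipschitz viscosity solution of
$A_{g_u}\in\partial\Gamma$ on $\R^n\setminus\{0\}$ is radial.

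\item \emph{Conformal normal coordinates} \cite{Gunther}; see
\cite[Section 2]{HJWXZ1} for uniformity. For each $a$ near the origin
there is a positive function $\varphi$ near $a$, with $\varphi(a)=1$
and $\dd\varphi(a)=0$, such that $g_\varphi$ has determinant one in its
normal chart $\Theta$ at $a$. The radius of the chart and the $C^{n+3}$
bounds on $\varphi$, $\Theta$ and the metric are uniform in $a$. In
this chart $g_\varphi=e^h$, with $\tr h=0$, $h(x)x=0$ and
$h=O(|x|^2)$. The Ricci tensor vanishes at the center.

\item \emph{Linear theory} \cite{BE}, \cite[Proposition 4.1]{KMS}. A
solution of $\cL_0\omega=0$ tending to zero at infinity lies in the
span of $Z,\partial_1U,\dots,\partial_nU$. It is thus determined by
$\omega(0)$ and $\nabla\omega(0)$. For $H\in\cV_{\le D}$ with
$D\le n-4$, the equation $\cL_0\psi_H=-c_1R_1(H)U$ has a solution with
$\psi_H(0)=0$, $\nabla\psi_H(0)=0$ and
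$|\partial^j\psi_H|\le C(1+r)^{D+2-n-j}$ for $j\le2$.

\item \emph{The Yamabe form.} Up to a positive factor, $\cQ_1$ is the
Pohozaev quadratic form of Khuri--Marques--Schoen. It is positive
definite on $\cV_{\le D}$ if $2\le D\le6$ and $4D<n\le29$. See
\cite[Appendix A]{KMS} for $n\le24$. See \cite[Appendix A]{HJWXZ1} for
$25\le n\le29$ and for its identification with the second variation
used here.

\item \emph{Punctures.} Consider a linear uniformly elliptic operator
with $C^2$ coefficients in dimension $n\ge3$. A classical supersolution
on a punctured ball that is bounded below is a distributional
supersolution on the whole ball, and the minimum principle applies
across the puncture. This is the classical removability of sets of zero
capacity.
\end{enumerate}

\section{Positivity of the quadratic form}\label{app:form}

\begin{proposition}\label{prop:form}
Let $D\ge2$ and $n>4D$. Suppose that $D\le3$, or that $D\le6$ and
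$n\le29$. Then $\cQ_1$ is positive definite and $\cQ_2$ is nonnegative
on $\cV_{\le D}$. Hence $\cQ$ is positive definite for every
$\kappa\ge0$.
\end{proposition}

\subsection{A Weyl identity and a moment criterion}
Let $W_H$ be the derivative at $\tau=0$ of the Weyl tensor of
$e^{\tau H}$. Its entries are polynomials of degree at most $D-2$. The
next lemma eliminates $\psi_H$ from $\cQ_2$. It is a quadratic version
of the Kazdan--Warner identity for the Gauss--Bonnet curvature; see
\cite{Lovelock,GHL}.

\begin{lemma}\label{lem:GB}
For $H\in\cV_{\le D}$,
\[
 4(n-2)(n-3)\,\cQ_2(H)
 =\int_{\R^n}z\,|W_H|^2\Bigl(\frac2{1+r^2}\Bigr)^{n-4}\dd y.
\]
\end{lemma}

\begin{proof}
The metric $g_0$ in \eqref{eq:path} is round, and
$\cQ_2(H)=\int z|E_H|^2\dd V_{g_0}$. Subtract from the Riemann tensor
of $g_\tau$ the tensor of constant curvature one built from $g_\tau$.
The difference vanishes at $\tau=0$. Its derivative $\mathcal R$ is
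therefore an algebraic curvature tensor that satisfies the second
Bianchi identity for $g_0$. It follows that
\[
 T^a_b=\delta^{a\,i_1i_2i_3i_4}_{b\,j_1j_2j_3j_4}\,
 \mathcal R_{i_1i_2}{}^{j_1j_2}\,\mathcal R_{i_3i_4}{}^{j_3j_4}
\]
is divergence free. The Ricci contraction of $\mathcal R$ is
$(n-2)E_H$, which is trace free. Its Weyl part $\mathcal W$ has norm
$|\mathcal W|_{g_0}=\frac14(1+r^2)^2|W_H|$. Since $n\ge5$, the trace of
$T$ is a nonzero multiple of
\[
 |\mathcal R|^2-4(n-2)^2|E_H|^2=|\mathcal W|^2-4(n-2)(n-3)|E_H|^2.
\]
On the sphere $\nabla^2z=-zg_0$, so $\diver(T\nabla z)=-z\tr T$. By
(A5), $|\mathcal R|_{g_0}\le C(1+r)^{D+2}$. The flux of $T\nabla z$
through $|y|=r$ is thus $O(r^{2D+4-n})$, which tends to zero. Hence
$\int z\tr T\dd V_{g_0}=0$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $e\ge0$ be an integer, $b>0$ and $c>2e+1$. The form
\begin{equation}\label{eq:moment}
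 q\longmapsto\int_0^\infty q(x)^2(x-1)\,x^{b-1}(1+x)^{-b-c}\dd x
\end{equation}
is positive definite on polynomials of degree at most $e$ if
$F_1,\dots,F_{e+1}>0$, where
\[
 F_j=\sum_{i=0}^j(-1)^i\binom ji\prod_{l=0}^{i-1}\frac{c-j-l}{b+l}.
\]
In particular,
\[
 F_1=\frac{b-c+1}b,\qquad F_2=\frac{(b-c+2)(b-c+5)-2b}{b(b+1)}.
\]
\end{lemma}

\begin{proof}
Let $\pi_j$ be the monic orthogonal polynomials for the weight
$x^{b-1}(1+x)^{-b-c}$. Rodrigues' formula gives
$\pi_j(x)=\pi_j(0)\,{}_2F_1(-j,j-c;b;-x)$, so $F_j=\pi_j(1)/\pi_j(0)$.
In the orthonormal basis, the matrix of \eqref{eq:moment} is the Jacobi
matrix minus the identity. Its leading minor of order $j$ is
$(-1)^j\pi_j(1)$. This has the sign of $F_j$, because the zeros of
$\pi_j$ are positive.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:form}}
\emph{Step 1. The form $\cQ_2$.}
Expand each entry of $W_H$ as a sum of terms $q(r^2)Y_\ell$, where
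$Y_\ell$ runs through an orthonormal basis of homogeneous harmonic
polynomials and has degree $\ell$. Then $\ell+2\deg q\le D-2$. By
Lemma~\ref{lem:GB}, $\cQ_2$ is a positive combination of the forms
\eqref{eq:moment} with $b=\frac n2+\ell$ and $c=\frac n2-3-\ell$. For
these values,
\[
 F_1=\frac{2\ell+4}b,\qquad
 F_2=\frac{(2\ell+5)(2\ell+8)-2\ell-n}{b(b+1)}.
\]
So the terms with $\deg q=0$ are always nonnegative, and those with
$\deg q\le1$ are nonnegative for $n<40$. This settles $D\le5$.

Let $D=6$, so that $25\le n\le29$. Only $\ell=0$ allows $\deg q=2$. The
algebraic Weyl tensors form an irreducible representation of $O(n)$.
Let $\cV'\subset\cV_{\le6}$ be its isotypic component, and let $\cV''$
be the sum of the other components. These spaces are orthogonal for the
invariant form $\cQ_2$. For $H\in\cV''$, Schur's lemma shows that $W_H$
has zero spherical means. Thus $\ell=0$ does not occur, and
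$\cQ_2\ge0$ on $\cV''$.

All traces of a Weyl tensor vanish, and so do its contractions with
three copies of $y$. By the first fundamental theorem for $O(n)$, the
space $\cV'$ is therefore spanned by the tensors $r^{2j}W_{acbd}y_cy_d$
with $0\le j\le2$. These are divergence free, so $\psi_H=0$ on $\cV'$.
Linearizing the Schouten tensor of \eqref{eq:path} gives
\[
 E_H=\frac{(1+r^2)^2}4
 \Bigl(\frac{r\partial_rH}{1+r^2}-\frac{\Delta H}{2(n-2)}\Bigr).
\]
Each entry is a sum of terms $(1+r^2)q(r^2)Y_2$ with $\deg q\le2$. Thus
$\cQ_2$ on $\cV'$ is a positive combination of the forms
\eqref{eq:moment} with $b=\frac n2+2$ and $c=\frac n2-3$. Here
\[
 F_1=\frac{12}{n+4},\qquad F_2=\frac{4(66-n)}{(n+4)(n+6)},\qquad
 F_3=\frac{240(36-n)}{(n+4)(n+6)(n+8)}.
\]
All three are positive.

\emph{Step 2. The form $\cQ_1$.}
By (A6), only the case $D\le3$ remains. This case is familiar from the
compactness theory of the Yamabe equation \cite{KMS}, and we include a
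short proof valid for all $n>4D$.

Let $H\in\cV_d$, $V=\diver H$ and $P=-\frac12\Delta H$. Differentiating
$Hy=0$ gives $y\cdot V=0$ and $Py=V$. If $d=2$, then $P$ is a constant
symmetric matrix, so $P=0$ and $V=0$.

Let $d=3$. Then $P_{ab}-\partial_aV_b-\partial_bV_a$ is symmetric,
linear in $y$, and annihilates $y$. It is therefore zero. Taking the
trace gives $\diver V=0$, and then $Py=V$ gives $\diver P=0$.
Integration by parts in $B_1$ yields, for means over the unit sphere,
\[
 \overline{H:P}=-2\,\overline{|V|^2},\qquad
 \overline{|P|^2}=2(n+2)\overline{|V|^2},\qquad
 \overline{|\partial H|^2}=3(n+4)\overline{|H|^2}-4\,\overline{|V|^2}.
\]
The first two identities and Cauchy--Schwarz give
$2\overline{|V|^2}\le(n+2)\overline{|H|^2}$. The last term in
\eqref{eq:R12} has zero spherical means. Hence
\[
 -4\,\overline{R_2(H)}=3(n+4)\overline{|H|^2}-6\,\overline{|V|^2}
 \ge6\,\overline{|H|^2}.
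\]

For $d=2,3$ we have thus shown that $R_1(H)=0$, so $\psi_H=0$, and that
$\overline{R_2(H)}\le-c|H|^2r^{2d-2}$. The cross terms between the two
degrees are odd and integrate to zero. Finally,
$\int r^{2d-2}ZU\dd y>0$ by Lemma~\ref{lem:moments}, with $e=0$,
$b=\frac n2+d-1$ and $c=\frac n2-d$. So $\cQ_1$ is positive definite.
\qed

\end{document}
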